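# BETA NUMBERS, SOBOLEV PARAMETRIZATIONS, AND MINIMAL SUBMANIFOLDS OF FINITE TOTAL CURVATURE IN HYPERBOLIC SPACE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We extend the theory of Weil–Petersson curves to submanifolds of every dimension and codimension, in answer to a question of Bishop. We show that a closed topological $d$-manifold in $\mathbf R^n$ bounds a minimal end of finite total curvature in $\mathbf H^{n+1}$ if and only if its beta numbers are $(d+1)$-summable. This happens if and only if it is locally parametrized by bi-Lipschitz maps of class $W^{2-1/(d+1),\,d+1}$. We also give three further characterizations, and we prove all of them for every exponent $p>d$.

## Contents

1. Introduction
2. Preliminaries
3. Minimal ends
4. Convex hulls
5. Epsilon sums
6. Sobolev parametrizations

## 1. Introduction

*Weil–Petersson curves* first arose in universal Teichmüller theory [TT06], and have since proved to be basic objects of metric geometry. Bishop showed in [Bis25] that they are the closed curves with square-summable beta numbers. They are also the chord-arc curves whose arclength parametrization lies in $H^{3/2}$, and the curves which bound minimal surfaces of finite topology and finite total curvature in hyperbolic space. Diaf–Moriani–Smaï–Smith–Trebeschi [DMSST26] recently obtained the lorentzian counterpart of this picture.

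In [Bis20], Bishop asked what becomes of this theory for surfaces of higher dimension, in codimension one or in general. He asked which beta sum is the right one, and whether its finiteness can be expressed through Sobolev parametrizations and through hyperbolic geometry. We answer these questions below.

**1.1. Minimal submanifolds of finite total curvature.** Throughout, $1\le d<n$, and $\Gamma\subset\mathbf R^n$ is a compact connected topological $d$-manifold without boundary. It may a priori be wild. Let $\mathcal D$ be the set of closed dyadic cubes $Q$ of side $\ell(Q)\le1$ which meet $\Gamma$. Following Jones [Jon90], define

$$\beta(Q):=\frac1{\ell(Q)}\inf_P\ \sup_{y\in\Gamma\cap3Q}\operatorname{dist}(y,P),$$

where $P$ ranges over affine $d$-planes.

We view $\mathbf H^{n+1}$ as $\{(x,t)\mid x\in\mathbf R^n,\ t>0\}$.

**Definition 1.1.1.** An *end over* $\Gamma$ is a connected, non-compact, smooth $(d+1)$-manifold $\Sigma$, with compact and possibly empty boundary, which is properly immersed in $\mathbf H^{n+1}$ and accumulates at infinity only on $\Gamma$. We denote its second fundamental form by $A$.

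The ends in our theorems accumulate on all of $\Gamma$ (Lemma 3.1.2).

**Theorem A.** *The following are equivalent.*

(a) *There is a minimal end over $\Gamma$ with $\int_\Sigma|A|^{d+1}<\infty$.*

(b) $\sum_{Q\in\mathcal D}\beta(Q)^{d+1}<\infty$.

(c) *Every point of $\Gamma$ has a neighbourhood in $\Gamma$ which is the image of a ball of $\mathbf R^d$ under a bi-Lipschitz map of class $W^{2-1/(d+1),\,d+1}$.*

For $d=1$ this is Bishop's theorem. To our knowledge, no such characterization was known for any $d\ge2$.

*Remark* 1.1.2. The exponent proposed in [Bis20] is $d$, and it must be increased. For a round sphere $\beta(Q)\simeq\ell(Q)$, so every generation of cubes contributes a definite amount to $\sum\beta(Q)^d$.

*Remark* 1.1.3. Bishop also asks about inscribed polyhedra and renormalized volumes. We do not treat polyhedra, nor asymptotic expansions of the volume. The total curvature in (a) generalizes the renormalized area in the form used in [DMSST26].

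**1.2. Convex hulls and other exponents.** Choose $x_Q\in\Gamma\cap Q$ for each $Q\in\mathcal D$. The *epsilon number*

$$\varepsilon(Q):=\inf_P\ \sup_{y\in\Gamma}\frac{\ell(Q)\operatorname{dist}(y,P)}{\ell(Q)^2+|y-x_Q|^2}$$

measures how tightly the whole of $\Gamma$ is pinched between spheres near $Q$.

Let $\mathrm{CH}(\Gamma)$ be the hyperbolic convex hull of $\Gamma$. Its *thickness* at $z\in\mathbf H^{n+1}$ is

$$\delta_r(z):=\inf_L\ \sup\{\operatorname{dist}(z',L)\mid z'\in\mathrm{CH}(\Gamma)\cap B(z,r)\},$$

where $L$ ranges over totally geodesic $(d+1)$-planes, and $\sup\emptyset=0$.

**Theorem B.** *For $d<p<\infty$, the following are equivalent.*

(1) $\sum_{Q\in\mathcal D}\beta(Q)^p<\infty$.

(2) $\sum_{Q\in\mathcal D}\varepsilon(Q)^p<\infty$.

(3) $\delta_2\in L^p(\mathbf H^{n+1})$.

(4) *There is a minimal end over $\Gamma$ with $A\in L^p\cap L^\infty$.*

(5) *$\Gamma$ is locally parametrized by bi-Lipschitz maps of class $W^{1+d/p,\,p}$.*

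(6) *$\Gamma$ is locally parametrized by bi-Lipschitz maps, and the orthogonal projections $T_x$ onto its tangent planes satisfy*

$$\int_\Gamma\int_\Gamma\frac{|T_x-T_y|^p}{|x-y|^{2d}}\,d\mathcal H^d(x)\,d\mathcal H^d(y)<\infty.$$

*When these hold, $\Gamma$ is the asymptotic boundary of an area-minimizing cycle modulo $2$. Outside a compact set, this cycle is smooth and satisfies $A\in L^p$.*

*Remark* 1.2.1. When $n=d+1\le6$, minimizers are smooth. In that case $\Gamma$ bounds a complete embedded minimal hypersurface with $A\in L^p$.

**1.3. Other related work.** Anderson [And82] solved the asymptotic Plateau problem in $\mathbf H^{n+1}$. Hardt–Lin [HL87] and Lin [Lin89] studied regularity at infinity for boundaries of class $C^{1,\alpha}$. De Oliveira [Oli93] showed that complete minimal submanifolds of finite total curvature extend continuously to infinity. Theorem A identifies their boundaries exactly, when these are embedded manifolds.

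Energies like that of (6) were studied by Blatt [Bla13] above the scale-invariant exponent, and by Käfer–von der Mosel [KM23] in a Möbius-invariant form. The implication from (1) to (5) belongs with the parametrization theorems of Toro [Tor94] and Müller–Šverák [MS95]. The criterion of David–Toro [DT12] requires $\sum_{Q\ni x}\beta(Q)^2$ to be bounded, which does not follow from (1) when $p>2$.

**1.4. Proofs of main theorems and structure of paper.** We prove Theorem B by following a cycle of implications.

| Implication | Result | Main tool |
|---|---|---|
| (1) ⇒ (2) | Theorem 5.2.1 | Quadratic majorant |
| (2) ⇒ (3) | Corollary 5.1.2 | Pinching between hemispheres |
| (3) ⇒ (4) | Corollary 4.1.2 | Minimizers modulo 2 |
| (4) ⇒ (5) | Theorem 6.1.1 | Bourgain–Brezis estimate |
| (5) ⇒ (6) ⇒ (1) | Lemma 6.5.1 | Morrey's inequality |

Theorem A is the case $p=d+1$, together with Lemma 3.2.2.

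The first three implications follow the scheme of [DMSST26, Sections 4 and 5], itself modelled on [Bis25]. Beta numbers are summed over ancestors to give a quadratic majorant. This majorant pinches the convex hull, and an elliptic estimate converts the pinching into a curvature bound.

Two difficulties are new when $d\ge2$. First, small beta numbers do not visibly prevent $\Gamma$ from collapsing towards a plane of lower dimension. We exclude this using the minimal submanifold itself (Sections 3 and 4). Second, there is no arclength parametrization. We construct a substitute by a continuity method along the level sets of the minimal submanifold (Section 6).

## 2. Preliminaries

We fix $p>d$. Constants $C$ may depend on $n$, $d$, $p$, $\Gamma$ and the end under consideration. They never depend on a point, a scale, or the small parameter $\eta$ of Section 6.

**2.1. Hyperbolic space.** The exterior of a hemisphere centred on $\mathbf R^n$ is convex. Hence, for compact $K\subset\mathbf R^n$,

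$$(x,t)\in\mathrm{CH}(K)\ \Longrightarrow\ \operatorname{dist}(x,K)\le t.\tag{2.1}$$

The unit vector field $e:=\nabla\log t$ satisfies

$$\nabla_Ye=-Y+\langle Y,e\rangle e.\tag{2.2}$$

**2.2. Sobolev spaces.** For a function $G$ on a $d$-dimensional domain $U$, we write

$$[G]_U^p:=\int_U\int_U\frac{|G(z)-G(z')|^p}{|z-z'|^{2d}}\,dz\,dz'.$$

This is the seminorm of $W^{d/p,p}(U)$. It changes by a bounded factor under bi-Lipschitz maps. On a unit ball it is dominated by the Lipschitz constant. It satisfies $[GH]\le\|G\|_\infty[H]+[G]\|H\|_\infty$.

On a ball $B$ of radius $r$, Morrey's inequality reads

$$\operatorname{osc}_Bu\le Cr\Big(\frac1{|B|}\int_B|Du|^p\Big)^{1/p}.\tag{2.3}$$

We use the following extension of a theorem of Bourgain–Brezis [BB07].

**Theorem 2.2.1** (Bousquet–Russ–Wang–Yung [BRWY19]). *Let $p>d\ge2$. For every compactly supported $1$-form $\alpha$ on $\mathbf R^d$ with coefficients in $W^{d/p,p}$, there is a $1$-form $\zeta$ such that*

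$$\mathrm d\zeta=\mathrm d\alpha\qquad\text{and}\qquad\|\zeta\|_\infty+[\zeta]_{\mathbf R^d}\le C[\alpha]_{\mathbf R^d}.$$

Their theorem covers $l$-forms with $d-k\le l\le d-1$, where $k$ is the largest integer less than $\min(p,d)$. Here $k=d-1$, so $l=1$ is allowed.

**2.3. Minimizers modulo 2.** We use the following standard facts about $(d+1)$-dimensional flat chains modulo $2$ [Fle66, Fed69].

- Every compact polyhedral cycle in $\mathbf H^{n+1}$ bounds a mass minimizer, which lies in its convex hull.
- Minimizers with locally bounded mass subconverge to a minimizer away from their boundaries. Their mass measures and supports converge too.
- A non-zero cycle supported in a connected $(d+1)$-manifold is that manifold with multiplicity one.
- A minimizer which is close, as a varifold, to a multiplicity-one plane is a smooth graph in a smaller ball [All72].

We also need a mass bound, for which we claim no novelty.

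**Lemma 2.3.1.** *A minimizer with no boundary in $B(z,2)$ has mass at most $C(n,d)$ in $B(z,1)$.*

*Proof.* Let $V(r)$ be the mass in $B(z,r)$. For almost every $r\in(1,2)$, the restriction to this ball has boundary of mass at most $V'(r)$. Apply the deformation theorem to this restriction, with a grid of small size $\rho$. Each face has multiplicity $0$ or $1$, so minimality gives

$$V\le C\rho^{d-n}+C\rho V'.$$

If $V(1)$ is large, choose $\rho$ so that $C\rho^{d-n}=V/2$. Then $V'\ge cV^{1+1/(n-d)}$ almost everywhere. Integrating over $(1,2)$ bounds $V(1)$. □

## 3. Minimal ends

We first describe ends whose curvature tends to zero. We then control the geometry of a minimal end by a single slowly varying function in $L^p$.

**3.1. The gradient flow of the height.** Let $\Sigma$ be an end over $\Gamma$. Write $e=e^\top+\nu$ for the tangent and normal parts of $e$. Let $X:\Sigma\to\mathbf R^n$ be the horizontal projection, and let $M_t$ be the level set of height $t$.

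Distances in $M_t$ are measured in the euclidean metric pulled back by $X$. Norms of vectors and tensors on $\Sigma$ are hyperbolic. Let $T(w)$ be the orthogonal projection of $\mathbf R^n$ onto the tangent plane at $w$ of the level set through $w$.

**Lemma 3.1.1.** *Suppose that $|A|\to0$ at infinity. For small $t_0$, the height has no critical point in $\{t\le t_0\}$, and its gradient lines define diffeomorphisms $\phi_t$ from each level in this region onto $M_t$. Parametrize these lines by $\sigma=\log(t_0/t)$. Then*

$$|\nu|(\sigma)\le e^{-\sigma}+\int_0^\sigma e^{\sigma'-\sigma}|A|\,d\sigma',\tag{3.1}$$

*so that $|\nu|\to0$. Moreover, if $Y$ is tangent to the levels and transported by the flow, then*

$$\Big|\frac{dX}{dt}\Big|\le2|\nu|,\qquad|\nabla T|\le C(|A|+|\nu|),\qquad\frac d{d\sigma}\log|Y|=1+o(1).\tag{3.2}$$

*Proof.* The sets $\Sigma\cap\{t\ge c\}$ are compact. Choose a regular value $t_0$ of the height, lower than $\partial\Sigma$, such that $M_{t_0}\neq\emptyset$ and $|A|\le1/2$ on $\{t\le t_0\}$. The flow is generated by $V=-e^\top/|e^\top|^2$. The normal and tangent parts of (2.2) give

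$$\nabla^\perp_V\nu=-\nu+\frac{A(e^\top,e^\top)}{|e^\top|^2},\qquad\operatorname{Hess}_\Sigma\log t=-g+(\mathrm d\log t)^2+\langle A,\nu\rangle,\tag{3.3}$$

where $g$ is the induced metric.

The first identity gives (3.1). It also keeps $|\nu|$ bounded away from $1$ along the lines issuing from $M_{t_0}$, so these lines exist for all $\sigma\geq0$. Their union with $\{t\ge t_0\}$ is open and closed in $\Sigma$, and is therefore all of $\Sigma$.

Decrease $t_0$ so that $|\nu|\le1/2$. The slope of a flow line is $|\nu|/|e^\top|$, which gives the first estimate of (3.2). By the conformal change formula, $t$ times the euclidean second fundamental form of $\Sigma$ is $O(|A|+|\nu|)$, which gives the second. The third follows from the Hessian in (3.3). □

The bound on $\nabla T$ yields the following *graph property*. For fixed $R$ and small $t$, the map $X$ sends the ball of radius $Rt$ about $w$ in $M_t$ to a graph over $T(w)$ of slope $o(1)$. In particular, a path in $M_t$ starting at $w$, whose image stays within $Rt/2$ of $X(w)$, remains in this ball.

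**Lemma 3.1.2.** *Suppose that $|A|\to0$ at infinity. Then $\Sigma$ accumulates on all of $\Gamma$. Moreover, for $x\in\Gamma$ and small $r$, some flat $d$-disk of radius $r$ centred at $x$ lies within $o(r)$ of $\Gamma$, uniformly in $x$.*

*Proof.* By (3.2), the limit $\pi(w):=\lim_{t\to0}X(\phi_tw)$ exists and is continuous in $w$. It lies in $\Gamma$, and $|\pi(w)-X(w)|=o(t)$ on $M_t$.

Let $t$ be small, and let $w\ne w'$ be at distance at most $t$ in $M_t$. By (3.2), the ratio $\operatorname{dist}(\phi_{t'}w,\phi_{t'}w')/t'$ increases to infinity as $t'\to0$. At the level $t'$ where it equals $1$, the graph property gives

$$|\pi(w)-\pi(w')|=(1+o(1))t'>0.$$

Thus $\pi:M_t\to\Gamma$ is locally injective. By invariance of domain its image is open. The image is also compact, so $\pi$ is onto.

Finally, write $x=\pi(w)$ with $w\in M_r$, and apply the graph property at $w$. □

**3.2. A slowly varying majorant.**

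**Lemma 3.2.1.** *Let $\Sigma$ be a minimal end with $A\in L^p\cap L^\infty$. Then $|A|\to0$ at infinity. There is a positive function $\omega\in L^p(\Sigma)$, tending to zero, with $\log\omega$ $1$-Lipschitz, such that near infinity*

$$|\nu|+|\nabla T|+|\nabla^2T|\le C\omega.\tag{3.4}$$

*Moreover, there are $\lambda_1<\lambda_2<1$ such that, along flow lines near infinity and for $\sigma'\le\sigma$,*

$$\omega(\sigma')\le e^{\lambda_1(\sigma-\sigma')}\omega(\sigma),\qquad|Y|(\sigma')\le e^{-\lambda_2(\sigma-\sigma')}|Y|(\sigma).\tag{3.5}$$

*Proof.* Since $A$ is bounded, $\Sigma$ is locally a graph over balls of definite size. Simons' identity is then a linear elliptic system for $A$ with controlled coefficients. Away from $\partial\Sigma$, this gives

$$(|A|+|\nabla A|)^p(w)\le C\int_{B_\Sigma(w,1)}|A|^p.$$

Hence $|A|\to0$, and the sectional curvatures of $\Sigma$ tend to $-1$.

Fix $\kappa\in(d,p)$. Intrinsic balls of radius $r$ have volume at most $Ce^{\kappa r}$. Indeed, take a large compact domain $K$. Points reached from the centre by a minimizing path avoiding $K$ are handled by the usual volume comparison. All other points lie in the $r$-neighbourhood of $K$, which is handled by volume comparison for tubes.

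Choose $\kappa/p<\lambda<\lambda_1<\lambda_2<1$, and define

$$\omega(w)^p:=\int_\Sigma e^{-\lambda p\operatorname{dist}(w,w')}\big(|A|^p+\mathbf 1_K\big)(w')\,d\mathrm{Vol}(w').$$

Since $\lambda p>\kappa$, Fubini's theorem gives $\omega\in L^p$. The function $\log\omega$ is $\lambda$-Lipschitz, so $\omega\to0$. By the first display, $|A|+|\nabla A|\le C\omega$ near infinity.

The speed of the flow tends to $1$, so (3.5) holds once $t_0$ is decreased. In particular $e^{-\sigma}\le C\omega$. Inserting these bounds in (3.1) gives $|\nu|\le C\omega$. Finally, (2.2) gives $|\nabla^\perp\nu|\le|A|+|\nu|$, and (3.4) follows. □

**Lemma 3.2.2.** *If $p\ge d+1$, then a minimal end with $A\in L^p$ has $A\in L^\infty$.*

*Proof.* This is the classical point-picking argument. If $A$ is unbounded, there are divergent points $w_k$ with $\Lambda_k:=|A(w_k)|\to\infty$ and $|A|\le2\Lambda_k$ on $B_\Sigma(w_k,1/\Lambda_k)$. After rescaling by $\Lambda_k$, the elliptic estimate above shows that the integral of $|A|^p$ over this ball is at least $c\Lambda_k^{p-d-1}\ge c$. This contradicts integrability. □

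## 4. Convex hulls

We now show that a thin convex hull contains a minimal end whose curvature is bounded by the thickness. No regularity of $\Gamma$ is assumed.

**4.1. Curvature and thickness.**

**Theorem 4.1.1.** *Suppose that $\delta_1(z)\to0$ as $z$ leaves compact sets. Then $\Gamma$ is the asymptotic boundary of a minimizing cycle $\Sigma\subset\mathrm{CH}(\Gamma)$. Outside a compact set, $\Sigma$ is smooth and satisfies*

$$|A(z)|\le C\delta_1(z).\tag{4.1}$$

*Furthermore, $\Sigma$ contains a minimal end over $\Gamma$.*

**Corollary 4.1.2.** *Condition (3) implies (4), as well as the last assertion of Theorem B.*

*Proof.* For $z'\in B(z,1)$ we have $\delta_1(z)\le\delta_2(z')$. Hence

$$\delta_1(z)^p\le C\int_{B(z,1)}\delta_2^p,$$

which tends to zero, so Theorem 4.1.1 applies. Integrate (4.1) over $\Sigma$, and use Fubini's theorem and Lemma 2.3.1. □

**4.2. Proof of Theorem 4.1.1.** We first construct $\Sigma$. Let $U_j$ be the open $1/j$-neighbourhood of $\Gamma$ in $\mathbf R^n$. Let $Z_j$ be a polyhedral cycle in $U_j$ representing the image of the fundamental class of $\Gamma$ modulo $2$. Choose $t_j\to0$ so small that $Z_j\times\{t_j\}\subset\mathrm{CH}(\overline U_j)$, and let $\Sigma_j$ be a minimizer with this boundary.

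The hulls $\mathrm{CH}(\overline U_j)$ decrease to $\mathrm{CH}(\Gamma)$. By Lemma 2.3.1, a subsequence of $(\Sigma_j)$ converges to a minimizing cycle $\Sigma\subset\mathrm{CH}(\Gamma)$.

We claim that $\Sigma\ne0$. By Alexander duality, some polyhedral $(n-d-1)$-cycle $c$ in $\mathbf R^n\setminus\Gamma$ links $\Gamma$ modulo $2$. Let $D$ be the euclidean cone over $c$ with vertex $(0,1)$. For large $j$, the cycle $c$ links $Z_j$, so $D$ meets $\Sigma_j+Z_j\times[0,t_j]$. It misses the second summand, so it meets $\Sigma_j$. By (2.1), the points of intersection stay in a compact subset of $\mathbf H^{n+1}$. Since supports converge, the claim follows. A compactly supported minimizing cycle is zero, so $\Sigma$ is not compact.

Now let $z_k\in\Sigma$ diverge, and move $z_k$ to a fixed point by an isometry. In the unit ball, $\Sigma$ then lies within $2\delta_1(z_k)$ of a totally geodesic $(d+1)$-plane $L_k$. Every subsequential limit is a non-zero cycle supported in a plane, and is therefore that plane with multiplicity one.

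By Allard's theorem, for large $k$, the set $\Sigma\cap B(z_k,1/2)$ is the graph over $L_k$ of a normal section $u$ with small $C^{1,\alpha}$ norm. The zero section also solves the minimal surface system. Thus $u$ solves a homogeneous linear elliptic system with controlled coefficients, and the Schauder estimates give

$$|A(z_k)|\le C\|u\|_{C^0}\le C\delta_1(z_k).$$

This proves (4.1).

Finally, take a small regular value $t_0$ of the height, and a component of $\Sigma\cap\{t\le t_0\}$. By (3.3), the height has no local minimum where $|A|<1$. This component is therefore non-compact, and is a minimal end over $\Gamma$. By Lemma 3.1.2, it accumulates on all of $\Gamma$. □

## 5. Epsilon sums

We now pass from beta numbers to the thickness of the convex hull. We denote by $Q^j$ the $j$-th dyadic ancestor of $Q$. Note that $B(x_Q,2^j\ell(Q))\subset3Q^j$.

**5.1. The epsilon numbers dominate the thickness.**

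**Lemma 5.1.1.** *Let $z=(x,t)$ with $t\le1$, and suppose that $B(z,2)$ meets $\mathrm{CH}(\Gamma)$. There is $Q\in\mathcal D$ with $t/2<\ell(Q)\le t$ and $|x-x_Q|\le Ct$, such that $\delta_2(z)\le C\varepsilon(Q)$.*

*Proof.* A cube $Q$ of this size and position exists by (2.1). Write $\ell=\ell(Q)$, and choose $\varepsilon>\varepsilon(Q)$ with a corresponding plane $P$. For $y_0\in P$ and a unit vector $v\perp P$, consider the set of points $(y,t')$ such that

$$\ell\,\langle y-y_0,v\rangle\le\varepsilon\big(\ell^2+|y-x_Q|^2+t'^2\big).$$

This set is either the exterior of a hemisphere or the whole space. Its ideal boundary contains $\Gamma$, so it contains $\mathrm{CH}(\Gamma)$. As $v$ is arbitrary, $\mathrm{CH}(\Gamma)\cap B(z,2)$ lies within hyperbolic distance $C\varepsilon$ of $P\times(0,\infty)$. □

Each cube is used by a set of points $z$ of bounded hyperbolic volume. The points with $t>1$ and $\delta_2\ne0$ form a bounded set. We deduce the following.

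**Corollary 5.1.2.** *Condition (2) implies (3).*

**5.2. The beta sum dominates the epsilon sum.**

**Theorem 5.2.1.** *Condition (1) implies (2).*

Condition (1) forces $\beta(Q)\to0$ as $\ell(Q)\to0$. The theorem follows from the next two lemmas, which use only this fact.

**Lemma 5.2.2.** *Suppose that $\beta(Q)\to0$. For every $\kappa>d$, each cube of $\mathcal D$ has at most $C2^{\kappa j}$ descendants of generation $j$ in $\mathcal D$.*

*Proof.* If $\beta(Q)\le2^{-j_0}$, then $Q$ has at most $C(n)2^{dj_0}$ such descendants of generation $j_0$. Fix $j_0$ so that this is less than $2^{\kappa j_0}$, and iterate. Only finitely many cubes violate the condition $\beta(Q)\le2^{-j_0}$. □

**Lemma 5.2.3.** *Suppose that $\beta(Q)\to0$. Then*

$$\varepsilon(Q)\le C\ell(Q)+C\sum_{j:\ Q^j\in\mathcal D}2^{-j}\beta(Q^j).\tag{5.1}$$

*Proof.* Write $\ell=\ell(Q)$, and let $P_j$ be an optimal plane for $\beta(Q^j)$.

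We first show that $\Gamma$ does not collapse. Test $\varepsilon(Q)$ with $P_j$, treating separately the points inside and outside $B(x_Q,2^j\ell)$. This gives

$$\varepsilon(Q)\le C\big(2^j\beta(Q^j)+2^{-j}\big).$$

Since $j$ is arbitrary, $\varepsilon(Q)\to0$. By Lemma 5.1.1, $\delta_1\to0$ at infinity, so Theorem 4.1.1 and Lemma 3.1.2 apply. Hence there is $r_1\in(0,1)$ with the following property. For $r\le r_1$, the set $\Gamma\cap B(x_Q,r)$ contains $d+1$ points close to the vertices of a regular $d$-simplex of radius $r/2$.

We next compare successive planes. Suppose that $2^{i+1}\ell\le r_1$, and take these points for $r=2^i\ell$. They lie within $Cr(\beta(Q^i)+\beta(Q^{i+1}))$ of both $P_i$ and $P_{i+1}$. Their projections onto $P_{i+1}$ form a uniformly non-degenerate affine basis. Therefore, for every $y\in\mathbf R^n$,

$$\operatorname{dist}(y,P_i)\le\operatorname{dist}(y,P_{i+1})+C\big(\beta(Q^i)+\beta(Q^{i+1})\big)\big(2^i\ell+|y-x_Q|\big).$$

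Now let $y\in\Gamma$, and let $j\geq0$ be least such that $|y-x_Q|\le2^j\ell$. If $2^j\ell\le r_1$, summing over $i<j$ gives

$$\operatorname{dist}(y,P_0)\le C2^j\ell\sum_{i\le j}\beta(Q^i).$$

Since $\ell^2+|y-x_Q|^2\ge4^{j-1}\ell^2$, the quotient defining $\varepsilon(Q)$ is at most $C\sum_i2^{-i}\beta(Q^i)$. If instead $2^j\ell>r_1$, this quotient is at most $C\ell$. □

*Proof of Theorem 5.2.1.* Choose $\kappa\in(d,p)$. By Lemma 5.2.2,

$$\sum_Q\ell(Q)^p<\infty\qquad\text{and}\qquad\sum_Q\beta(Q^j)^p\le C2^{\kappa j}\sum_Q\beta(Q)^p.$$

Since $\sum_j2^{-j(1-\kappa/p)}<\infty$, the result follows from (5.1) and Minkowski's inequality. □

## 6. Sobolev parametrizations

The gradient flow parametrizes the level sets of an end, but its distortion may be unbounded. We therefore descend in small steps, and correct the parametrization after each one.

**6.1. A moving frame.**

**Theorem 6.1.1.** *Condition (4) implies (5).*

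Let $\Sigma$ be as in (4), let $\omega$ be given by Lemma 3.2.1, and fix a small $\eta>0$. After a dilation, we may suppose that the conclusions of Section 3 hold on $\{t\le1\}$, and that

$$\sup_{\{t\le1\}}\omega+\|\omega\|_{L^p(\{t\le1\})}\le\eta.$$

Set $M:=M_1$ and $T_M:=T|_M$. By (3.4), each ball of radius $100$ in $M$ is a graph whose first three derivatives are $O(\eta)$. We use these graphs as coordinates.

The derivative of a map from $M$ to $\mathbf R^n$ is regarded as an $n\times n$ matrix which vanishes on the normal space. For a function $G$ on $M$, we write

$$[G]:=\sup_B\,[G]_B,\qquad\|G\|:=\|G\|_\infty+[G],$$

where $B$ ranges over unit balls. Using balls of another fixed radius changes $[G]$ by a bounded factor.

**Lemma 6.1.2.** *There is a smooth matrix field $\theta$ on $\Sigma\cap\{t\le1\}$, equal to $T$ on $M$, such that*

$$\theta^*\theta=T,\qquad\theta\theta^*=T_M\circ\phi_1,\qquad|\nabla\theta|\le C\omega.$$

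*Proof.* Let a prime denote $d/d\sigma$. Solve $\theta'=\theta T'$ along flow lines, starting from $\theta=T$ on $M$. Since $TT'T=0$, the relation $\theta=\theta T$ is preserved and $\theta\theta^*$ is constant along flow lines. This gives both identities. Also $|\theta'|\le C\omega$.

Let $Y$ be tangent to the levels and invariant under the flow, and set $\alpha=(Y\theta)\theta^*$. Differentiating $\theta=\theta T$ and $TT'T=0$ along $Y$ gives

$$Y\theta=\alpha\theta+\theta\,(YT),\qquad\alpha'=\theta\big((YT)T'-T'(YT)\big)\theta^*.$$

Thus $|\alpha'|\le C\omega^2|Y|\le C\omega|Y|$. On $M$ we have $|\alpha|\le C\omega|Y|$. Integrating, and using (3.5) with $\lambda_1<\lambda_2$, we obtain $|\alpha|\le C\omega|Y|$ everywhere. □

**6.2. Good parametrizations.** For a bi-Lipschitz homeomorphism $f:M\to M_\tau$, with $0<\tau\le1$, we write

$$F:=X\circ f,\qquad\Theta:=\theta\circ f,\qquad E:=\Theta\,DF.$$

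Then $DF=\Theta^*E$.

**Definition 6.2.1.** The map $f$ is *$\gamma$-good* if

$$\sup_z\operatorname{dist}(\phi_1f(z),z)\le\gamma,\qquad\|E-T_M\|_\infty\le\gamma,\qquad[DF]\le\gamma.$$

**Lemma 6.2.2.** *There is $\gamma_0>0$ with the following property. If $\eta$ is small and $f$ is $\gamma_0$-good, then on every ball $B=B(z_0,10)$ the map $F$ is $2$-bi-Lipschitz, and*

$$[\Theta]_B+\|\Theta-T_M(z_0)\|_{L^p(B)}\le C\eta.$$

*Proof.* In coordinates, $DF$ is within $C(\gamma_0+\eta)$ of an isometric embedding almost everywhere. Its $L^p$ mean oscillation on every ball is at most $C(\gamma_0+\eta)$. Apply (2.3) to $F$ minus the linear map given by the mean of $DF$ on a ball of radius $|z-z'|$ about $z$. This proves the first assertion.

For the second, set

$$h(z,y):=\begin{cases}\omega(\phi_yf(z))&\text{if }\tau\le y\le1,\\ (y/\tau)\,\omega(f(z))&\text{if }0<y<\tau.\end{cases}$$

We claim that, for $r=\operatorname{dist}(z,z')\le2$,

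$$|\Theta(z)-\Theta(z')|\le C\int_0^{r/2}\big(h(z,y)+h(z',y)\big)\frac{dy}y.\tag{6.1}$$

The points $f(z)$ and $f(z')$ are joined in $M_\tau$ by a path of length at most $2r$. If $r/2\le\tau$, we integrate $|\nabla\theta|\le C\omega$ along this path.

Otherwise, flow the path up to the level $r/2$. By (3.2), its points move horizontally by at most $C\eta r$. By the graph property, its endpoints are then at bounded hyperbolic distance in $\Sigma$. We integrate $|\nabla\theta|$ along the two flow lines and across this level. This proves (6.1).

By Hardy's inequality, the supremum of $[\Theta]^p$ over unit balls in $B$ is at most a constant times

$$I:=\int_0^1\int_Bh(z,y)^p\,dz\,\frac{dy}{y^{d+1}}.$$

Let $y\ge\tau$, and fix a ball of radius $y$ in $M_y$. The set of $z\in B$ for which $\phi_yf(z)$ lies in this ball has an image under $F$ of diameter at most $Cy$. Since $F$ is bi-Lipschitz, this set has measure at most $Cy^d$. As $\omega$ varies slowly,

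$$y^{-d}\int_Bh(z,y)^p\,dz\le C\int_{M_y}\omega^p,$$

where $M_y$ carries its hyperbolic volume. By the coarea formula, the range $y\ge\tau$ contributes at most $C\eta^p$ to $I$. Since $p>d$, the range $y<\tau$ contributes at most $C\int_{M_\tau}\omega^p\le C\eta^p$. Hence $I\le C\eta^p$.

Finally, integrating along flow lines gives

$$|\Theta(z)-T_M(\phi_1f(z))|\le C\int_0^1h(z,y)\frac{dy}y.$$

By Hölder's inequality, the right-hand side has $L^p(B)$ norm at most $CI^{1/p}$. Since $T_M$ is $C\eta$-Lipschitz, the $L^p$ bound follows. This bound also controls the pairs of distant points in $[\Theta]_B$. □

**6.3. Approximate primitives.** The next lemma shows that $E$ is exact up to an error of size $\eta$, and not merely $\gamma_0$. The cancellation used is that of the classical Jacobian estimates (compare [BN11]). We denote by $B_r$ the ball of radius $r$ about the origin of $\mathbf R^d$.

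**Lemma 6.3.1.** *Let $F:B_5\to\mathbf R^n$ be $3$-Lipschitz, and let $\Theta$ be a bounded matrix field on $B_5$. There is a Lipschitz map $u:B_2\to\mathbf R^n$ such that*

$$\|\mathrm du-\Theta\,\mathrm dF\|_{L^\infty(B_2)}+[\mathrm du-\Theta\,\mathrm dF]_{B_2}\le C[\Theta]_{B_5}.$$

*Proof.* When $d=1$, take a primitive. Suppose that $d\ge2$. Let $\Theta_y$ and $F_y$ be mollifications at scale $y\le1$, and set

$$\psi_y:=y\big(\partial_y\Theta_y\,\mathrm dF_y-\mathrm d\Theta_y\,\partial_yF_y\big).$$

Then

$$\partial_y(\Theta_y\,\mathrm dF_y)=\psi_y/y+\mathrm d(\Theta_y\,\partial_yF_y).$$

Let $\overline\Theta$ be the mean of $\Theta$. Integrating in $y$, we see that $\Theta\,\mathrm dF$ differs on $B_4$ by an exact form from

$$\alpha:=(\Theta_1-\overline\Theta)\,\mathrm dF_1-\int_0^1\psi_y\frac{dy}y.$$

Let $\chi$ be a cutoff function supported in $B_3$ and equal to $1$ on $B_2$. After multiplication by $\chi$, the first term of $\alpha$ has Lipschitz norm at most $C[\Theta]_{B_5}$.

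For the second term, let $m(z,y)$ be the mean oscillation of $\Theta$ on $B(z,y)$. Since $F$ is Lipschitz,

$$|\psi_y|+y|\nabla\psi_y|\le Cm(\cdot,y).$$

Set $N(y):=\|m(\cdot,y)\|_{L^p(B_3)}$. By Jensen's inequality and Fubini's theorem,

$$\int_0^1N(y)^p\frac{dy}{y^{d+1}}\le C[\Theta]_{B_5}^p.$$

For $\xi\in\mathbf R^d$, we also have

$$\|(\chi\psi_y)(\cdot+\xi)-\chi\psi_y\|_{L^p}\le C\min(1,|\xi|/y)\,N(y).$$

Since $0<d/p<1$, Hardy's inequalities now give $[\chi\alpha]_{\mathbf R^d}\le C[\Theta]_{B_5}$.

Apply Theorem 2.2.1 to each component of $\chi\alpha$, obtaining $\zeta$. The form $\Theta\,\mathrm dF-\zeta$ is bounded and closed on $B_2$, and we take $u$ to be a primitive. □

**6.4. The continuity method.**

**Lemma 6.4.1.** *Let $\gamma_0$ and $\eta$ be small. If $M_\tau$ has a $\gamma_0$-good parametrization, then it has a $C_0\eta$-good one, where $C_0$ does not depend on $\tau$ or $\eta$.*

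*Proof.* Let $f$ be $\gamma_0$-good. By Lemma 6.2.2, $[\Theta]\le C\eta$ and $\|E\|\le C$.

Take a maximal $1$-separated set $\{z_a\}$ in $M$. Let $\{\chi_a\}$ be a partition of unity with bounded derivatives, where $\chi_a$ is supported in $B(z_a,3/2)$. On the coordinate ball $B^a$ of radius $2$ about $z_a$, Lemma 6.3.1 provides $u_a$ with

$$\|Du_a-E\|_{L^\infty(B^a)}+[Du_a-E]_{B^a}\le C\eta.$$

We first match these local maps. Write $T_a=T_M(z_a)$. By Lemma 6.2.2, $Du_a-T_aDF$ has $L^p$ norm at most $C\eta$. By (2.3), $u_a-T_aF$ is within $C\eta$ of a constant. Next, $F$ is within $C\eta$ of $X\phi_1f$, and $M$ is $C\eta$-flat near $z_a$. Thus $(1-T_a)F$ is also within $C\eta$ of a constant. After translating $u_a$, we therefore have

$$|u_a-F|\le C\eta.$$

On overlaps, the differences $u_a-u_b$ and their derivatives are $O(\eta)$. Consequently $v:=\sum\chi_au_a$ satisfies

$$|v-F|\le C\eta,\qquad\|Dv-E\|\le C\eta.$$

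We now project back to $M$. Let $\Pi$ be the nearest point projection onto the local graph of $M$ about $z$. Define $g:M\to M$ by $X(g(z))=\Pi(v(z))$. Then $\operatorname{dist}(g,\phi_1f)\le C\eta$.

Write $Dg$ for $D(X\circ g)$. Since $\Theta\Theta^*E=E$,

$$Dg-E=D\Pi(v)\,(Dv-E)+\big(D\Pi(v)-\Theta\Theta^*\big)E.$$

The matrix $D\Pi(v)$ is $C\eta$-Lipschitz, and lies within $C\eta$ of $T_M\circ\phi_1f=\Theta\Theta^*$. Hence

$$\|Dg-E\|\le C\eta.$$

In coordinates, $g$ therefore differs from the identity by a map whose supremum and Lipschitz constant are $O(\gamma_0+\eta)$. Thus $g$ is a $2$-bi-Lipschitz homeomorphism of $M$.

Set $\tilde f:=f\circ g^{-1}$. Then $\phi_1\tilde f$ is within $C\eta$ of the identity. Let $(Dg)^+$ be the pseudo-inverse of $Dg$. It is a Lipschitz function of $Dg$, so $\|(Dg)^+\|\le C$. By the chain rule,

$$(\tilde E-T_M)\circ g=(E-Dg)(Dg)^+.$$

Hence $\|\tilde E-T_M\|\le C\eta$. Finally, $D\tilde F=\tilde\Theta^*\tilde E$, with $\tilde\Theta=\Theta\circ g^{-1}$. Since $[\tilde\Theta]$ and $[T_M]$ are $O(\eta)$, we obtain $[D\tilde F]\le C\eta$. □

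*Proof of Theorem 6.1.1.* Enlarge $C_0$ so that the identity of $M$ is $C_0\eta$-good. Choose $\eta$ so that $2C_0\eta<\gamma_0$.

Fix $\tau_0>0$. The flow and $\theta$ are smooth on the compact set $\{\tau_0\le t\le1\}$. There is therefore a step size $s>0$ with the following property. If $\tau_0\le\tau'\le\tau\le1$, if $\tau-\tau'\le s$, and if $f:M\to M_\tau$ is $C_0\eta$-good, then $\phi_{\tau'}\circ f$ is $\gamma_0$-good. Indeed, the derivative of $F$ changes by $(G\circ f)\,DF$, where $G$ is a matrix field on $M_\tau$ whose $C^1$ norm tends uniformly to zero with $\tau-\tau'$.

Alternating this step with Lemma 6.4.1, we reach $\tau_0$ after finitely many steps. Thus every level $M_\tau$ has a $C_0\eta$-good parametrization $f_\tau$.

The maps $X\circ f_\tau$ are $2$-bi-Lipschitz on unit balls. Their images lie within $C\eta\tau$ of $\Gamma$. As $\tau\to0$, a subsequence converges uniformly to a map $F:M\to\Gamma$. This map is $2$-bi-Lipschitz on unit balls, and $[DF]<\infty$ by lower semicontinuity. By invariance of domain $F$ is open, and it is therefore onto. Its restrictions to small balls are the required parametrizations. □

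**6.5. Return to the beta sum.**

**Lemma 6.5.1.** *Condition (5) implies (6), and (6) implies (1).*

*Proof.* Let $F$ be a bi-Lipschitz chart, and write $\mathbf T(z):=T_{F(z)}$. This projection is a Lipschitz function of $DF(z)$, so (5) gives $[\mathbf T]<\infty$ in each chart. This controls the integral in (6) near the diagonal. Away from the diagonal the integrand is bounded. Hence (5) implies (6).

Now assume (6), and cover $\Gamma$ by finitely many charts. For each small cube $Q$, we have $\Gamma\cap3Q\subset F(B_Q)$, where $F$ is one of these charts and $B_Q$ is a ball of radius $C\ell(Q)$. The balls of a given generation have bounded overlap.

For almost all $z,z'\in B_Q$,

$$|(1-\mathbf T(z'))DF(z)|\le C|\mathbf T(z)-\mathbf T(z')|.$$

Apply (2.3) to $(1-\mathbf T(z'))F$, and average over $z'$. This gives

$$\beta(Q)^p\le\frac C{\ell(Q)^{2d}}\int_{B_Q}\int_{B_Q}|\mathbf T(z)-\mathbf T(z')|^p\,dz\,dz'.$$

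The sum of $\ell(Q)^{-2d}$ over the cubes with $z,z'\in B_Q$ is at most $C|z-z'|^{-2d}$. Summing over $Q$ proves (1). □

This closes the cycle of Section 1.4, and proves Theorems A and B.
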